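\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\agm}{\operatorname{AGM}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\tD}{\widetilde{D}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{Body-centered cubic and square crystals\\ from a four species Coulomb system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Four species of particles in a neutralizing background repel each other through the Coulomb potential, with strengths that depend on the species. For a nonempty open set of strengths we find the ground state among all periodic configurations in which the species have equal density. The period lattice, the number of particles and their positions are arbitrary. In three dimensions the unique ground state is the body-centered cubic lattice, each species occupying a face-centered cubic sublattice. In two dimensions it is the square lattice. The proof constructs a sharp linear programming bound and needs no computer.
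\end{abstract}

\section{Introduction}

Electrons in a uniform background, ions in a white dwarf and the spherical micro-domains of a block copolymer are all expected to settle on the body-centered cubic (BCC) lattice. To prove such a statement one must compare this lattice with every other arrangement of points, and not only with other lattices. Here we carry out the comparison for a Coulomb system of several species.

Our starting point is the work of Luo, Ren and Wei \cite{lrw} on triblock copolymers. They place four discs, two of each species, at the lattice and half lattice points of a planar cell, and optimize the shape of the cell. The square wins when the relative strength of the cross interaction lies in $[B,1-B]$, $B=0.1867...$. This raises the question of whether unequal Coulomb repulsion can force a non-hexagonal crystal when no lattice arrangement is imposed. We give each of the four discs a species of its own, free all the positions, and ask the question in space as well as in the plane.

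Let $d\in\{2,3\}$ and let $\Lambda\subset\R^d$ be a lattice with cell volume $|\Lambda|$. Denote by $G_\Lambda$ the $\Lambda$-periodic function of mean zero with
\[ -\Delta G_\Lambda=\sum_{p\in\Lambda}\delta_p-\frac1{|\Lambda|}. \]
The symbol $G_\Lambda(0)$ stands for $\lim_{p\to0}(G_\Lambda-\Gamma)(p)$, where $\Gamma(p)=\frac1{4\pi|p|}$ if $d=3$ and $\Gamma(p)=-\frac1{2\pi}\log|p|$ if $d=2$. A configuration $X=(X_0,X_1,X_2,X_3)$ is admissible if, for some $\Lambda$ and some $N\ge1$, the $X_j$ are disjoint $\Lambda$-periodic sets with $N$ points per cell each, and $|\Lambda|=2N$. The last condition only fixes the unit of length.

The species are labeled by $\Z/4\Z$, and $|j-l|\in\{0,1,2\}$ is the cyclic distance of two labels. Given $\gamma=(\gamma_0,\gamma_1,\gamma_2)$, the energy per particle is
\begin{equation}\label{energy}
 \mathcal{F}_\gamma(X)=\frac1{4N}\sum_{j,l=0}^3\gamma_{|j-l|}\sum_{p\in X_j/\Lambda}\ \sum_{p'\in X_l/\Lambda}G_\Lambda(p-p').
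\end{equation}

Let $L$ be the lattice of points of $\Z^d$ with even coordinate sum, $h=(\frac12,\dots,\frac12)$, $e_1=(1,0,\dots,0)$, and
\[ X^*=(L,\ L+h,\ L+e_1,\ L+h+e_1). \]
The union of these four sets is the dual lattice $L^*$. If $d=3$, then $L$ is face-centered cubic and $L^*$ is BCC. If $d=2$, both are square lattices.

\begin{theorem}\label{t-main}
Let $d=2$ or $3$. There is a nonempty open cone $\mathcal{U}_d\subset(0,\infty)^3$ such that for every $\gamma\in\mathcal{U}_d$ the matrix $[\gamma_{|j-l|}]$ is positive definite and the following hold.
\begin{enumerate}
\item Every admissible $X$ satisfies $\mathcal{F}_\gamma(X)\ge\mathcal{F}_\gamma(X^*)$.
\item Equality holds if and only if $X$ is the image of $X^*$ under an isometry of $\R^d$.
\end{enumerate}
The cone contains a point $\gamma^*=(1+c_4,\,c_2,\,1-c_4)$ with $0<c_2,c_4\le\frac23$.
\end{theorem}

A rough quadrature, which is neither rigorous nor used below, puts $\gamma^*$ near the ray through $(1,0.30,0.50)$ if $d=3$ and through $(1,0.25,0.71)$ if $d=2$. We do not estimate the size of $\mathcal{U}_d$. The theorem makes no claim about the degenerate cases $\gamma_2=\gamma_0$, which is the two species system, and $\gamma_2=\gamma_1=\gamma_0$, which is Wigner's one species problem.

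The theorem carries over to assemblies of discs or balls. Replace the points by disjoint balls of a fixed radius less than $\sqrt d/4$, and dilate by a factor $t$. By the mean value property, as in \cite[Section 2]{lrw}, perimeter plus Coulomb energy per unit volume equals $C_1t^{-1}+t^2(C_2\mathcal{F}_\gamma(X)+C_3)$. The constants $C_1,C_2>0$ and $C_3$ do not depend on $X$, $\Lambda$ or $N$. Hence the centers of a minimal assembly form a dilated copy of $X^*$.

Most earlier results compare lattices with lattices. In the plane the hexagonal lattice is best for one species \cite{co,ss}, and two interlaced lattices are treated in \cite{lrw,lw-mh}. In space, after the work of Ren and Wei \cite{rw}, Muratov and Novaga \cite{mn} showed with computer assistance that BCC has the least Coulomb energy among Bravais lattices; see also \cite{lw-ss,qchl}. Among all configurations, the Coulomb problem was solved in dimensions $8$ and $24$ in \cite{ckmrv,ps}. Computer-assisted proofs for the hexagonal lattice were announced in 2026 \cite{openai,ms}. Three dimensional crystallization is known for other kinds of interaction, such as short range potentials with a three body term \cite{ft} and band limited potentials \cite{suto}. To our knowledge, Theorem \ref{t-main} is the first crystallization theorem for a Coulomb system in three dimensions.

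The proof begins with Lemma \ref{l-lp}, a matrix version of the linear programming bound of Cohn, Elkies and Kumar \cite{ce,ck}. Matrix and colored versions for packings appear in \cite{lov,salmon}. We look for the auxiliary functions in Viazovska's form \cite{v,ckmrv}, a squared sine times a Laplace transform. This form suits our problem because the squared distances between any two given species of $X^*$ lie in one progression of step $2$, as they do in $E_8$. Like Hartman, Maz\'a\v{c} and Rastelli \cite{hmr}, we use the modular function $\lambda$ as a coordinate. Lemma \ref{l-magic} then reduces the construction to three functional equations on a strip.

We do not solve these equations in closed form. Instead we rewrite them with positive kernels and obtain a solution with the right signs as a fixed point, in Lemma \ref{l-positive}. This determines $\gamma^*$. The estimates it needs are in the appendix. To pass from $\gamma^*$ to an open set we use the fact that $7$ is not a sum of three squares.

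\section{Derivation of the functional equations}

For a triple $u=(u_0,u_1,u_2)$ let
\[ Hu=\tfrac12\,(u_0+2u_1+u_2,\ u_0-u_2,\ u_0-2u_1+u_2). \]
Then $H^2=1$, and the matrix $[u_{|j-l|}]$ has eigenvalue $2(Hu)_{|n|}$ on the vector $(i^{jn})_j$. Put $(s_0,s_1,s_2)=(0,\frac d4,1)$, so that $|p|^2\in s_{|j|}+2\Z$ for $p\in X^*_j$. A function of $s>0$ is viewed as a radial function on $\R^d$ through $s=|p|^2$, and $\hat g(\xi)=\int g(p)e^{-2\pi i p\cdot\xi}\,dp$.

\begin{lemma}\label{l-lp}
Let $g$ and $k$ be triples of continuous nonnegative functions of $s>0$ that decay faster than any power at infinity. Suppose that $g\in L^1(\R^d)$ and
\begin{equation}\label{split}
 H\hat g+k=\frac{2}{\pi s}H\gamma .
\end{equation}
Suppose also that, for $j=0,1,2$, the functions $g_j$ and $k_j$ vanish on $X_j^*\setminus\{0\}$, and that $g_j(s)>0$ if $s\notin s_j+2\Z$. Then parts 1 and 2 of Theorem \ref{t-main} hold for $\gamma$.
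\end{lemma}

\begin{proof}
A comparison of Fourier coefficients gives, for $p\notin\Lambda$,
\[ 8\pi\gamma\,G_\Lambda(p)=\sum_{p'\in\Lambda}g(p+p')-\frac{\hat g(0)}{|\Lambda|}+\frac1{|\Lambda|}\sum_{\xi\in\Lambda^*\setminus\{0\}}Hk(\xi)\,e^{2\pi i\xi\cdot p}. \]
In particular $g_0-8\pi\gamma_0\Gamma$ has a limit $\beta$ at the origin. Let $\varrho_n(\xi)=\sum_ji^{jn}\sum_{p\in X_j/\Lambda}e^{2\pi i\xi\cdot p}$. Substitution in \eqref{energy} yields
\begin{align*}
 8\pi\mathcal{F}_\gamma(X)=\beta-(H\hat g)_0(0)
 &+\frac1{4N}\sum_{j,l}\sum_{p\in X_j/\Lambda}\ \sum_{p'\in X_l\setminus\{p\}}g_{|j-l|}(p-p')\\
 &+\frac1{16N^2}\sum_{\xi\in\Lambda^*\setminus\{0\}}\sum_{n=0}^3k_{|n|}(\xi)|\varrho_n(\xi)|^2 .
\end{align*}
The first two terms do not depend on $X$, $\Lambda$ or $N$, and both sums are nonnegative. For $X=X^*$ and $\Lambda=L$ the first sum vanishes. So does the second, because $\varrho_0$ is supported on $X_0^*$, $\varrho_2$ on $X_2^*$, and $\varrho_1,\varrho_3$ on $X_1^*\cup X_3^*$. This proves part 1.

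If equality holds, then $|p-p'|^2\in s_{|j-l|}+2\Z$ for all $p\in X_j$, $p'\in X_l$. Assume $0\in X_0$. Then $X_0$ generates an even integral lattice $L'\supset\Lambda$, whose cell volume is rational and at most $2$. If $d=3$, Gauss's theorem on the densest lattice packing \cite{cs} shows that $L'$ is congruent to $L$. If $d=2$, the only other even lattice with cell area at most $2$ is hexagonal with area $\sqrt3$, which is irrational. So after an isometry $X_0=L'=L$. For any other point $p$ and any $p'\in L$, the number $|p-p'|^2-|p|^2$ is even, hence $p\in L^*$. The congruences now put $X_2$ in $L+e_1$, and $X_1$, $X_3$ in the two remaining cosets, one in each. They fill these cosets by density. A reflection in a coordinate hyperplane exchanges the last two cosets, and part 2 follows.
\end{proof}

Let $\mathcal{A}$ be the space of functions on the strip $|\im r|\le\pi$ that are continuous, holomorphic inside, real on $\R$, and of at most exponential growth. For $\rho\in\R$ and $F\in\mathcal{A}$ set
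\[ x=\frac{e^\rho}{1+e^\rho},\qquad a=\log x,\qquad b=-\log(1-x),\qquad \cC F(\rho)=\re F(\rho+i\pi). \]
Thus $a<0<b$ and $a+b=\rho$. We regard $F(a)$ and $F(b)$ as functions of $\rho$. With $\delta=1-\frac d4$ and $\agm$ the arithmetic-geometric mean, define
\[ w_3=\agm(1,\sqrt x)^{2\delta},\qquad w_2=e^{-\delta a}w_3,\qquad w_4=e^{\delta b}w_3 . \]
Since $\agm(u,v)/\sqrt{uv}$ increases with $|\log(u/v)|$,
\begin{equation}\label{w}
 x^{\delta/2}\le w_3\le1,\qquad w_3\ \text{increases and}\ x^{-\delta/2}w_3\ \text{decreases with}\ x.
\end{equation}
For $c=(c_2,c_3,c_4)\in\R^3$, the equations for $P,Q,m\in\mathcal{A}$ are
\begin{equation}\label{S}
\begin{aligned}
 \cC P+P(a)+m(b)&=c_2w_2,\\
 \cC Q+Q(b)+m(a)&=c_4w_4,\\
 \cC m+Q(a)+P(b)&=-c_3w_3,
\end{aligned}
\qquad\qquad P(0)=Q(0)=0 .
\end{equation}

To connect \eqref{S} with \eqref{split} we recall some classical facts \cite{bb}. Let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta functions of $\tau$, and $\lambda=\theta_2^4/\theta_3^4=1-\theta_4^4/\theta_3^4$. The shift $\tau\to\tau+1$ multiplies $\theta_2$ by $e^{i\pi/4}$ and exchanges $\theta_3$ and $\theta_4$. The inversion $\tau\to-1/\tau$ exchanges $\theta_2$ and $\theta_4$ and multiplies all three by $\sqrt{\tau/i}$. The function $r=\log\lambda(\tau)$ maps
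\[ \Omega=\{\tau:\ \im\tau>0,\ |\re\tau|\le1,\ |\tau\pm\tfrac12|\ge\tfrac12\} \]
into the strip. If $x=\lambda(it)$, then $r(it)=a$, $r(i/t)=-b$, $r(it\pm1)=\rho\pm i\pi$, and $w_j=t^{-2\delta}\theta_j(it)^{-4\delta}$.

Write $[u_2,u_3,u_4]$ for the triple $(u_3+u_4,\,u_2,\,u_3-u_4)$, so that $H[u_2,u_3,u_4]=[u_4,u_3,u_2]$. To a solution of \eqref{S} we attach $\gamma=[c_2,c_3,c_4]$ and two triples of functions on $\Omega$:
\begin{equation}\label{phi}
 \phi=\big[\theta_2^{4\delta}P(r),\,-\theta_3^{4\delta}Q(r),\,\theta_4^{4\delta}m(r)\big],\qquad
 \psi=\big[\theta_2^{4\delta}Q(-r),\,-\theta_3^{4\delta}P(-r),\,\theta_4^{4\delta}m(-r)\big].
\end{equation}
The solution is called tempered if $\phi(it)$ and $\psi(it)$ are $O(t^2)$ as $t\to\infty$.

\begin{lemma}\label{l-magic}
Let $(P,Q,m)$ solve \eqref{S} with $m(0)=0$. For large $s$ define
\begin{equation}\label{gk}
 g_j(s)=4\sin^2\frac{\pi(s-s_j)}2\int_0^\infty\phi_j(it)e^{-\pi ts}\,dt,
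\end{equation}
and define $k_j$ in the same way from $\psi_j$. Then $g$ and $k$ extend analytically to $s>0$ and decay faster than any power, $g\in L^1(\R^d)$, and \eqref{split} holds. As $s\to0$,
\begin{equation}\label{origin}
 g=2\gamma\int_1^\infty t^{-2\delta}e^{-\pi ts}\,dt+O(1),\qquad k=\frac2{\pi s}H\gamma+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Because $P$, $Q$ and $m$ vanish at $0$, both $\phi$ and $\psi$ are $O(e^{-1/|\tau|})$ as $\tau\to0$ in $\Omega$. This gives the decay of $g$ and $k$.

Let $Z=\operatorname{diag}(e^{i\pi s_j})$, so that $Z[u_2,u_3,u_4]=[e^{i\pi d/4}u_2,u_4,u_3]$. On the halves $\pm\re\tau\ge0$ of $\Omega$ define $U_\pm(\tau)=Z^{\mp1}\phi(\tau\mp1)$ and $V_\pm(\tau)=Z^{\mp1}\psi(\tau\mp1)$. Consider the involution $f^\sharp(\tau)=(\tau/i)^{-2\delta}Hf(-1/\tau)$. At $\tau=it$ the transformation rules give
\begin{align*}
 U_\pm=V_\mp^\sharp&=\big[-\theta_2^{4\delta}P(\rho\mp i\pi),\ \theta_3^{4\delta}m(\rho\mp i\pi),\ -\theta_4^{4\delta}Q(\rho\mp i\pi)\big],\\
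 \psi^\sharp&=\big[\theta_2^{4\delta}m(b),\ -\theta_3^{4\delta}P(b),\ \theta_4^{4\delta}Q(b)\big].
\end{align*}
By analytic continuation $U_\pm=V_\mp^\sharp$ on the corresponding half of $\Omega$. On the imaginary axis, \eqref{S} and its image under $\sharp$ read
\[ 2\phi-U_+-U_-=2t^{-2\delta}\gamma-2\psi^\sharp,\qquad 2\psi-V_+-V_-=2H\gamma-2\phi^\sharp . \]

Let $I_\alpha^\beta f=-i\int_\alpha^\beta f(\tau)e^{i\pi\tau s}\,d\tau$, taken along the hyperbolic geodesic. Expanding the squared sine, we get $g=2I_0^\infty\phi-I_1^\infty U_+-I_{-1}^\infty U_-$. For large $s$ the last two paths can be moved to pass through $i$. The same applies to $k$, so
\begin{align*}
 g&=2I_0^i\phi-I_1^iU_+-I_{-1}^iU_-+2I_i^\infty(t^{-2\delta}\gamma-\psi^\sharp),\\
 k&=2I_0^i\psi-I_1^iV_+-I_{-1}^iV_-+2I_i^\infty(H\gamma-\phi^\sharp).
\end{align*}
These expressions are analytic for $\re s>0$ and imply \eqref{origin}. The $L^1$ norm of $e^{i\pi\tau|p|^2}$ is $(\im\tau)^{-d/2}$, so the integrals for $g$ converge absolutely in $L^1(\R^d)$. The Fourier transform followed by $H$ sends $I_\alpha^\beta f$ to $-I_{-1/\alpha}^{-1/\beta}f^\sharp$. Therefore
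\[ H\hat g=2I_i^\infty\phi^\sharp+I_{-1}^iV_-+I_1^iV_++2I_0^i(H\gamma-\psi), \]
and $H\hat g+k=2I_0^\infty H\gamma$, which is \eqref{split}.
\end{proof}

\section{Positivity property of two kernels}

We first invert the operator $\cL F=\cC F+F(a)$. The substitution $r=-2\log\cosh\frac z2$ turns $F\in\mathcal{A}$ into an even function on $|\im z|\le\pi$, $z\ne\pm i\pi$. A function of $\rho$ becomes a function of $z>0$, extended evenly, through
\[ x=\sech^2\frac z2,\qquad a=-2\log\cosh\frac z2,\qquad b=2\log\coth\frac z2 . \]
In this variable the operator is translation invariant: $\cL F=F(z)+\re F(z+i\pi)$. Let
\[ \omega(z)=\frac z{\sinh z},\qquad \kappa=\frac{\omega}{\pi^2},\qquad K(z,z')=\kappa(z-z')+\kappa(z+z')-2\omega(z)\kappa(z'), \]
and define
\[ \cG f=\int_0^\infty K(z,z')f(z')\,dz',\qquad \langle f\rangle=4\int_0^\infty\kappa f\,dz,\qquad \E f=\int_0^\infty(12\kappa''+4\kappa)f\,dz . \]
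Then $\langle1\rangle=\E1=1$. Since $K$ is even in each variable and vanishes when either is zero, $f$ may be as singular as $z^{-2}$ at the origin. Taylor expansion of $K$ gives
\begin{equation}\label{slope}
 \cG f=\frac{z^2}{12}\,\E f+O(z^4)=-\frac r3\,\E f+O(r^2).
\end{equation}

\begin{lemma}\label{l-G}
Let $f\in C^1(\R)$ satisfy $|f|+|\partial_\rho f|\le C(e^{-\rho/2}+e^\rho)$. Then $F=\cG f$ is the only element of $\mathcal{A}$ with
\[ \cL F=f,\qquad F(0)=0,\qquad F=O(|e^{-r/2}|+|e^r|). \]
If $f$ is also integrable near $z=0$, then $\cG f+\frac12\langle f\rangle\omega=o(e^{r/2})$ as $r\to+\infty$ along $\R$.
\end{lemma}

\begin{proof}
We have $\kappa(z+i\pi)=-\kappa(z)-i/(\pi\sinh z)$. Hence $\cL\omega=0$, and by the Plemelj formula $\cG f$ is continuous up to the boundary with $\cL\cG f=f$. The growth bound for large $|\re z|$ follows from the decay of $\kappa$. The end $\re r\to+\infty$ corresponds to $v=z-i\pi\to0$, where $e^r\sim-4/v^2$. For small $v$ and $z'$,
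\[ K=\frac{-2iz'^2}{\pi v(v^2-z'^2)}+O\Big(\frac{z'^2}{|v|}\Big). \]
Since $f=O(z'^{-2})$ and $\partial_{z'}f=O(z'^{-3})$, the integral is $O(|v|^{-2})$. If $f$ is integrable near $0$, then $\cG f+\frac12\langle f\rangle\omega=\kappa*f$. This is $o(|v|^{-1})$ for imaginary $v$ by dominated convergence.

For uniqueness let $\cL F=0$. The relation $F(z+i\pi)+2F(z)+F(z-i\pi)=0$ continues $F$ meromorphically, with at most double poles in $i\pi\Z$. The function $F(z+i\pi)+F(z)$ is odd, changes sign under $z\to z+i\pi$, and is $O(e^{|\re z|/2})$ at infinity. So it is a multiple of $1/\sinh z$. After we subtract a multiple of $\omega$, the function $F$ itself changes sign under $z\to z+i\pi$. It is then entire, and zero by its growth. Finally $F(0)=0$ forces the multiple of $\omega$ to vanish.
\end{proof}

Applying $\cL$ to $1$, $e^{\pm r/2}$, $r$ and $e^r$, we read off
\begin{equation}\label{ident}
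 \sigma:=\cG1=\frac{1-\omega}2,\quad \cG x^{\pm1/2}=e^{\pm r/2}-\omega,\quad \cG(2a+b)=r,\quad \cG(2\cosh b-2)=\omega-e^r .
\end{equation}
From now on, inequalities for $\cG f$ refer to $z>0$, that is, to $r=a<0$. The expansion $\sigma(a)=\sum_{n\ge1}(1-x)^n/(4n^2-1)$ shows that
\begin{equation}\label{sigma}
 0<\sigma(a)\le\min\Big\{\frac{1-x}2,\ \frac{|a|}3\Big\}.
\end{equation}

\begin{lemma}\label{l-tp}
The kernel $K$ is positive on $(0,\infty)^2$, and $\E$ is the mean for a probability measure. Suppose that $f$ changes sign once, from negative to positive as $z$ increases. If $\E f>0$ or $\langle f\rangle=0$, then $\cG f>0$. If instead $f$ is nonincreasing in $z$, then $\cG f\le(\E f)\,\sigma$.
\end{lemma}

\begin{proof}
Since $2\omega=\sech*\sech$,
\[ K_0(z,z'):=\kappa(z-z')+\kappa(z+z')=\frac2{\pi^2}\int_0^\infty\frac{\cosh z\,\cosh z'\,\cosh^2u\ du}{(\sinh^2z+\cosh^2u)(\sinh^2z'+\cosh^2u)} . \]
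By Cauchy's determinant and the composition formula \cite{karlin}, every minor of $K_0$ at increasing points of $[0,\infty)$ is positive. Now $K(z,z')=K_0(z,z')-K_0(z,0)K_0(0,z')/K_0(0,0)$. The minors of order two show that $K>0$ and that $K(z,\cdot)/\kappa$ is strictly increasing. The minors of order three show that $K(z,\cdot)/K(z_1,\cdot)$ is increasing when $0<z_1<z$. Letting $z_1\to0$, we find that $\varpi=12\kappa''+4\kappa$ is positive and that $K(z,\cdot)/\varpi$ is nondecreasing.

If $f$ changes sign at $z_0$, it follows that
\[ \cG f(z)\ge\frac{K(z,z_0)}{\varpi(z_0)}\,\E f,\qquad \cG f(z)>\frac{K(z,z_0)}{4\kappa(z_0)}\,\langle f\rangle . \]
For the last assertion apply the first inequality to $\E f-f$.
\end{proof}

We shall need the following means:
\begin{equation}\label{moments}
\begin{gathered}
 \langle b\rangle=\frac{14\zeta(3)}{\pi^2}=1.705...,\qquad \langle b^2\rangle=\frac{2\pi^2}3,\qquad \langle2a+b\rangle=0,\\
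 \E b=\langle b\rangle-\frac{12}{\pi^2}<0.49,\quad \E b^2=\langle b^2\rangle-6<0.58,\quad \E(2a+b)=-3,\quad \E(2\cosh b-2)=1 .
\end{gathered}
\end{equation}
The last two follow from \eqref{slope} and \eqref{ident}. The third follows from \eqref{ident} and the last part of Lemma \ref{l-G}, as $\omega\sim\frac\pi2e^{r/2}$. For the others, integrate by parts with $\partial_zb=-2/\sinh z$ and $\sinh z\sinh\frac b2=1$:
\[ \langle b^n\rangle=\frac{2^{n+2}}{(n+1)\pi^2}\int_0^\infty\frac{u^{n+1}\,du}{\sinh u},\qquad \E b^n=\langle b^n\rangle-\frac{12n}{\pi^2}\int_0^\infty b^{n-1}(z\coth z)''\,dz . \]
The last integral is $1$ if $n=1$, and $\int_0^\infty(\omega-\omega'')\,dz=\pi^2/4$ if $n=2$.

The second kernel acts in the variable $r$. Let $T(r)=\pi^{-2}r\coth r$ and $\ell=T''$. Then $\ell>0$ and $\int_\R\ell=2/\pi^2$.

\begin{lemma}\label{l-ell}
Let $f\in C^1(\R)$ be bounded, with $f'=O(e^{|\rho|})$. A real function $M$ with $M''=\ell*f$ extends to an element of $\mathcal{A}$ that is $O(e^{|r|})$ and satisfies $M(\rho)-\cC M=f$.
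\end{lemma}

\begin{proof}
Up to a real affine function, which $1-\cC$ annihilates, $M(r)=\int\big(T(r-\rho)-T(\rho)+rT'(\rho)\big)f(\rho)\,d\rho$. Since $T(r+i\pi)=T(r)+\frac i\pi\coth r$, the claim follows from the Plemelj formula.
\end{proof}

\section{The equations on the real axis}

Let $\check f(\rho)=f(-\rho)$. This reflection exchanges $x$ with $1-x$, and $a$ with $-b$. Define $\tG f$ as the reflection of $\cG\check f$. It solves $\cC F+F(b)=f$, and inequalities for it refer to $r>0$.

Given $c\in\R^3$ and $\mu\in\R$, put
\[ v_2=c_2w_2-\mu,\qquad v_3=c_3w_3+\mu,\qquad v_4=c_4w_4-\mu . \]
For $M\in C^2(\R)$ with $M(0)=0$ and $M''$ bounded, define $P,Q,D,\tD$ and $\Sigma$ by
\begin{gather}
 P=\cG\big(v_2-M(b)\big),\qquad Q=\tG\big(v_4-M(a)\big),\label{PQ}\\
 \begin{aligned}
 D&=\cG\big(v_3-v_4+Q(b)-\tD(b)-M(b)\big),\\
 \tD&=\tG\big(v_3-v_2+P(a)-D(a)-M(a)\big),
 \end{aligned}\label{DD}\\
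 \Sigma=v_3-D(a)-\tD(b)-\mathcal{B}M,\label{Sigma}
\end{gather}
where
\[ \mathcal{B}M=M(a)+M(b)-M(\rho)=\int_a^0\!\!\int_0^bM''(u+u')\,du'\,du . \]
The rectangle of integration has area $|a|b\le\log^22<0.481$.

The pair \eqref{DD} has exactly one solution with $D/\sigma$ and $\tD/\check\sigma$ bounded. Indeed, $P(a)=O(e^{-\delta a})$ and $Q(b)=O(e^{\delta b})$. So the known terms in the first line are $O(e^{b/2})$, and by Lemma \ref{l-tp} their image under $\cG$ is $O(\sigma)$. The second line is symmetric. Moreover \eqref{sigma} and \eqref{moments} give
\begin{equation}\label{sixth}
 \cG\big(\check\sigma(b)\big)\le\tfrac13\,\cG b\le\tfrac16\,\sigma ,
\end{equation}
so the right side of \eqref{DD} is a contraction. In particular $\Sigma$ is bounded.

\begin{lemma}\label{l-reduced}
Suppose that
\begin{equation}\label{sumrules}
 \langle v_2-M(b)\rangle=0,\qquad \langle\check v_4-\check M(b)\rangle=0,
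\end{equation}
and that $M''=\ell*\Sigma$. Then $D=-Q-M$ and $\tD=-P-M$, and $(P,Q,M+\mu)$ is a tempered solution of \eqref{S}.
\end{lemma}

\begin{proof}
The derivative bounds required in Lemmas \ref{l-G} and \ref{l-ell} follow from \eqref{w} and differentiation of $K$. So all five functions lie in $\mathcal{A}$ and are $O(e^{|r|})$. The first two equations of \eqref{S} follow from \eqref{PQ}. Furthermore
\begin{align*}
 \cC D&=v_3-v_4+Q(b)-\tD(b)-M(b)-D(a),\\
 \cC Q&=v_4-M(a)-Q(b),\\
 \cC M&=M(a)+M(b)-v_3+D(a)+\tD(b).
\end{align*}
Thus $F=D+Q+M$ has $\cC F=0$. By reflection $F$ is entire and $F(r+2\pi i)=-F(r)$. Its growth leaves only $F=\alpha e^{r/2}+\alpha'e^{-r/2}$. As $r\to-\infty$, $D$ is bounded, $M=O(r^2)$, and $Q=o(e^{-r/2})$ by \eqref{sumrules} and Lemma \ref{l-G}. Hence $\alpha'=0$, and $F(0)=0$ gives $\alpha=0$. In the same way $\tD+P+M=0$. The formula for $\cC M$ now becomes the third equation of \eqref{S}.

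As $r\to-\infty$ we have $P=O(e^{-\delta r})$, while $M$ and $Q=-D-M$ are $O(r^2)$. Since $\theta_2^{4\delta}=O(e^{\delta r})$, this gives $\phi(it)=O(t^2)$. The bound for $\psi$ is symmetric.
\end{proof}

\begin{lemma}\label{l-any}
For every $c\in\R^3$, \eqref{S} has a tempered solution.
\end{lemma}

\begin{proof}
Given a bounded continuous function $M''$, the conditions \eqref{sumrules} determine $\mu$ and $\nu=M'(0)$. By Lemma \ref{l-reduced} it is enough to show that the affine map $M''\to\ell*\Sigma$ is a contraction in the supremum norm. Its linear part is obtained by setting $c=0$. So let $c=0$ and $|M''|\le1$. Then \eqref{sumrules} gives
\[ |\mu|+\langle b\rangle|\nu|\le\tfrac12\langle b^2\rangle<3.29 . \]
Subtracting \eqref{PQ} from \eqref{DD}, we find $D=P+3\mu n$, where $n=\cG(1-\check n(b))$. By \eqref{sixth}, $\frac56\sigma\le n\le\sigma$. Therefore
\[ D=\mu(3n-\sigma)-\cG(M(b)),\qquad 0\le3n-\sigma\le2\sigma,\qquad |\cG(M(b))|\le(0.49|\nu|+0.29)\,\sigma, \]
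and likewise for $\tD$. Since $\sigma(a)+\check\sigma(b)\le\frac12$,
\[ |\Sigma|\le|\mu|+\tfrac12(0.49|\nu|+0.29)+0.481<4 . \]
Hence the linear part has norm at most $8/\pi^2<1$.
\end{proof}

The solutions in Lemma \ref{l-any} need not satisfy $m(0)=0$, and we know nothing about their signs. To obtain both properties we let $c_2$ and $c_4$ be unknowns.

\begin{lemma}\label{l-positive}
For some $c^*=(c_2,1,c_4)$ with $0<c_2,c_4\le\frac23$, the system \eqref{S} has a tempered solution with $m(0)=0$ whose triples $\phi^*,\psi^*$ are positive on the imaginary axis. For $0<t\le1$, all their components at $it$ are bounded below by a positive multiple of $\theta_3^{4\delta}|r|$.
\end{lemma}

\begin{proof}
Take $c_3=1$, $\mu=0$, $M'(0)=0$, and let $M''$ range over the continuous functions with values in $[0,2/\pi^2]$. Determine $c_2$ and $c_4$ from \eqref{sumrules}. We prove in the appendix that then
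\begin{equation}\label{key}
 0\le c_2,c_4\le\tfrac23,\qquad 0<\Sigma\le1,\qquad D>0,\quad \tD>0,\qquad D'(0)<0<\tD'(0).
\end{equation}
Consequently $M''\to\ell*\Sigma$ maps this closed convex set into itself. The map is continuous for locally uniform convergence, by dominated convergence in each term of the Neumann series for \eqref{DD}. Its image is uniformly Lipschitz. The Schauder--Tychonoff theorem gives a fixed point, and Lemma \ref{l-reduced} gives a tempered solution with $m=M$.

At the fixed point $m''>0$, so $m\ge0$ and $c_2,c_4>0$. By \eqref{w}, the functions $c_2w_2-m(b)$ and $c_4\check w_4-\check m(b)$ are strictly increasing in $z$. Lemma \ref{l-tp} and \eqref{sumrules} imply that $P>0$ for $r<0$ and $Q>0$ for $r>0$. Also $P'(0)=-\tD'(0)\ne0$ and $Q'(0)=-D'(0)\ne0$. On the imaginary axis $0<\theta_4<\theta_3$, so
\[ \phi_1^*=\theta_2^{4\delta}P,\qquad \phi_0^*\ge\phi_2^*=-\theta_3^{4\delta}Q-\theta_4^{4\delta}m\ge\theta_3^{4\delta}D . \]
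The same holds for $\psi^*$ with $Q(-r)$ and $\tD(-r)$ in place of $P$ and $D$. Since $\theta_2/\theta_3\to1$ as $t\to0$, the lemma follows.
\end{proof}

\section{Solutions with poles}

A term $t^ne^{7\pi t}$ in $\phi_2$ gives the integral in \eqref{gk} a pole at $s=7$ and can remove the zero of $g_2$ there. We can afford this, because no point of $\Z^d$ has squared length $7$.

\begin{lemma}\label{l-poles}
For $n=0,1$, the system \eqref{S} with $c=0$ has a solution $S_n$ for which
\[ \phi(it)=\psi(it)=(0,\,0,\,2t^ne^{7\pi t})+O(t)\quad\text{as } t\to\infty . \]
The solution $S_0$ has $m(0)\ne0$.
\end{lemma}

\begin{proof}
Let $y=e^r$. Take real rational functions $R_0,R_1$, bounded at infinity, with poles only at $0$ and $1$, and with $R_1(1-y)=-R_1(y)$. Set
\[ Q=rR_1(y)+R_0(y),\qquad P=\check Q,\qquad m=-rR_1\Big(\frac y{y-1}\Big)-R_0\Big(\frac y{y-1}\Big)-R_0\Big(\frac1{1-y}\Big). \]
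Then $m$ is even in $r$ and belongs to $\mathcal{A}$. At $r=a$, $b$ and $\rho+i\pi$ the variable $y$ equals $x$, $\frac1{1-x}$ and $\frac x{x-1}$. Substitution shows that the three left sides in \eqref{S} vanish. We therefore have a solution as soon as $Q$ is regular and zero at $y=1$.

Near $y=\lambda=0$, the nome $q=e^{i\pi\tau}$ and the function $\tau/i+r/\pi$ are holomorphic in $y$. Let $R(y)$ be the principal part of $q^{-7}\theta_3^{-4\delta}$ at $y=0$, and take $R_1=\frac n\pi\big(R(y)-R(1-y)\big)$. Choose the principal part of $R_0$ at $0$ so that
\[ Q=-(\tau/i)^nq^{-7}\theta_3^{-4\delta}+O(|r|)\quad\text{as } y\to0 . \]
Choose its principal part at $1$ and its constant term so that $Q$ is regular and zero at $y=1$. The second equation of \eqref{S} gives $m(a)=-t^ne^{7\pi t}\theta_4^{-4\delta}+O(t)$, and clearly $P(a)=O(t)$. This is the required behavior of $\phi=\psi$.

If $n=0$, then $R_0=R(1)-R(y)$ and $m(0)=-2R(1)$. Because $dy/(1-y)=\theta_2^4\,dq/q$,
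\[ R(1)=\operatorname*{Res}_{y=0}\frac{q^{-7}\theta_3^{-4\delta}}{1-y}\,dy=\text{the coefficient of $q^7$ in }\theta_2^4\,\theta_3^{d-4}. \]
The series $\theta_2^4$ consists of the odd powers of $q$, with positive coefficients. The even powers in $1/\theta_3=\prod_{j\ge1}\frac{1+(-q)^j}{1-(-q)^j}$ and in its square have positive coefficients. Hence $R(1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $S^*$ be the solution in Lemma \ref{l-positive} and $\gamma^*=[c_2,1,c_4]$. Both $\gamma^*$ and $H\gamma^*=(1+c_2,c_4,1-c_2)$ have positive components. The same is true of nearby $\gamma$, whose matrices are therefore positive definite. Since $\mathcal{F}_\gamma$ is linear in $\gamma$, it suffices to prove parts 1 and 2 for all $c$ close to $c^*$.

Let $\varepsilon=|c-c^*|$. Lemma \ref{l-any}, applied to a basis of $\R^3$, provides a tempered solution $S(c-c^*)$ that depends linearly on $c-c^*$. Consider
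\[ S^*+S(c-c^*)+\varepsilon S_1+\varepsilon'S_0 , \]
where $\varepsilon'$ is chosen so that $m(0)=0$. By Lemma \ref{l-poles} this is possible, and $|\varepsilon'|\le C\varepsilon$. Lemma \ref{l-magic} gives $g$ and $k$ satisfying \eqref{split}. We check the signs and zeros of $g$; the argument for $k$ is identical.

As $P$, $Q$ and $m$ vanish at $0$, Lemma \ref{l-positive} gives $|\phi_j-\phi_j^*|\le C\varepsilon\phi_j^*$ for $t\le1$. For $t\ge1$,
\[ \phi-\phi^*=\big(0,\,0,\,2(\varepsilon t+\varepsilon')e^{7\pi t}\big)+O(\varepsilon t^2). \]
Let $\Phi_j(s)$ be the integral in \eqref{gk}, continued meromorphically to $s>0$. Let $\Phi_j^*>0$ be the one for $\phi^*$. We distinguish three ranges of $s$.

Our solutions form a bounded subset of a finite dimensional space, so \eqref{origin} is uniform. Hence there is $\eta\in(0,\frac12)$, independent of small $\varepsilon$, such that $g_j>0$ on $(0,\eta]$.

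On $[\eta,8]$ we have
\[ \Phi=\Phi^*+O(\varepsilon)+\Big(0,\ 0,\ \frac{2\varepsilon}{\pi^2(s-7)^2}+\frac{2\varepsilon'}{\pi(s-7)}\Big). \]
The last entry vanishes if $\varepsilon=0$, and otherwise it is at least $-\varepsilon'^2/(2\varepsilon)\ge-C\varepsilon$. So $\Phi_j>0$ for small $\varepsilon$.

For $s\ge8$, the range $t\ge1$ contributes $O(\varepsilon e^{-\pi s})$ to $\Phi_j-\Phi_j^*$, while $\Phi_j^*\ge e^{-\pi s}\int_0^1\phi_j^*\,dt$. So $\Phi_j\ge(1-C\varepsilon)\Phi_j^*>0$.

Thus $g_j$ and $k_j$ are nonnegative, and positive outside $s_j+2\Z$. They vanish at the positive points of $s_j+2\Z$, except possibly at $s=7$ when $j=2$. Since $X_2^*\subset\Z^d$ and $7$ is not a sum of three squares, Lemma \ref{l-lp} applies.
\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\begin{proof}[Proof of \eqref{key}]
Here $v_2=c_2w_2$, $v_3=w_3$, $v_4=c_4w_4$, and $0\le M\le r^2/\pi^2$.

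\medskip\noindent Step 1. The constants.
We have $c_2=\langle M(b)\rangle/\langle w_2\rangle$ and $c_4=\langle\check M(b)\rangle/\langle\check w_4\rangle$. Both numerators lie in $[0,\frac23]$ by \eqref{moments}. From \eqref{w},
\begin{equation}\label{wlow}
 w_2\ge e^{-\delta a/2}\ge1,\qquad \check w_4\ge\big(\tfrac12\sinh z\big)^\delta=e^{-\delta(2a+b)/2}\ge1-\tfrac\delta2(2a+b).
\end{equation}
So both denominators are at least $1$, and $0\le c_2,c_4\le\frac23$. If $d=2$, Jensen's inequality gives $\langle w_2\rangle\ge e^{\langle b\rangle/8}>1.237$. Also $\langle\check w_4\rangle\ge\frac4{\pi^2}\int_0^\infty ze^{-z/2}\,dz=\frac{16}{\pi^2}$. Hence in that case $c_2\le0.54$ and $c_4\le0.42$.

\medskip\noindent Step 2. Bounds for $P$ and $Q$.
We claim that, at $r=a$,
\begin{equation}\label{Gw}
 \sigma\le\cG w_2\le w_2,\qquad \sigma\le\cG\check w_4\le\check w_4,\qquad \cG w_3\le w_3/\sqrt2\ \ \text{if } x\le\tfrac14 .
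\end{equation}
The lower bounds follow from \eqref{wlow} and \eqref{ident}. For the upper bounds let first $d=2$. The function $\agm$ is concave, increasing and homogeneous of degree one, and $\cG$ is positive. So by \eqref{ident},
\[ \cG\agm(1,x^{\pm1/2})\le\agm(\tfrac12,x^{\pm1/2}). \]
The lower sign gives the bound for $w_2$. The upper sign gives the bound for $w_3$, by the monotonicity stated before \eqref{w}. Next, $\check w_4\le\frac12x^{-1/2}(1+\sqrt{1-x})\le x^{-1/2}-\frac14x^{1/2}$, and $\omega\ge x$. Therefore
\[ \cG\check w_4\le x^{-1/2}-\tfrac14x^{1/2}-\tfrac34\omega\le x^{-1/2}\big(1-\tfrac14x-\tfrac34x^2\big)\le x^{-1/2}(1-x)^{1/4}\le\check w_4 . \]
The weights for $d=3$ are the square roots of those for $d=2$, and $\cG\sqrt f\le\sqrt{\cG f/2}$ by the Cauchy--Schwarz inequality. This proves \eqref{Gw}.

Lemma \ref{l-tp} gives $0\le\cG(M(b))\le\pi^{-2}(\E b^2)\,\sigma\le0.06\,\sigma$, and the same holds for $\check M$. Hence
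\begin{equation}\label{PQb}
 (c_2-0.06)\,\sigma(a)\le P(a)\le c_2w_2,\qquad (c_4-0.06)\,\check\sigma(b)\le Q(b)\le c_4w_4 .
\end{equation}

\medskip\noindent Step 3. Bounds for $D$ and $\tD$.
We show that the contraction \eqref{DD} preserves the closed set
\begin{equation}\label{box}
 0\le D\le\cG w_3,\qquad 0\le\tD\le\tG w_3 .
\end{equation}
Its fixed point then lies in this set. The upper bounds are preserved because of \eqref{PQb}.

In the set \eqref{box} we have $D\le\sigma$ and $\tD\le\check\sigma$. By \eqref{PQb} and \eqref{sigma}, the new $D$ and the reflection of the new $\tD$ are each at least $\cG f$, where
\[ f=w\,(1-c\,e^{\delta b})-\frac{1.06-c}3\,b-\frac{b^2}{\pi^2}. \]
Here $(w,c)=(w_3,c_4)$ for $D$, and $(w,c)=(\check w_3,c_2)$ for $\tD$. In both cases $b/w$ increases with $x$, by \eqref{w}. So $f/w$ increases with $z$, and $f$ changes sign once, from negative to positive. It remains to check that $\E f>0$.

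Since $e^{b/2}+e^{-3b/2}\ge4\cdot3^{-3/4}>\frac74$, we have $e^{\delta b}\le\frac87\cosh b$. Two integrations give $e^{\delta b}-1\le\delta b+\frac47\delta^2(2\cosh b-2)$. With \eqref{moments}, \eqref{w} and Jensen's inequality we obtain
\[ \E(e^{\delta b}-1)\le0.49\,\delta+\tfrac47\delta^2,\qquad \E w_3\ge e^{-0.873\,\delta},\qquad \E\check w_3\ge e^{-0.245\,\delta}. \]
Because $w\le1$,
\[ \E f\ge(1-c)\,\E w-c\,\E(e^{\delta b}-1)-\frac{0.49}3(1.06-c)-0.06 . \]
The right side decreases in $c$, so Step 1 leads to the following table.
\begin{center}
\begin{tabular}{l|cccc}
 & $c\le$ & $\E w\ge$ & $\E(e^{\delta b}-1)\le$ & $\E f\ge$\\ \hline
 $d=3$, $D$ and $\tD$ & $2/3$ & $0.80$ & $0.16$ & $0.03$\\
 $d=2$, $D$ & $0.42$ & $0.64$ & $0.39$ & $0.04$\\
 $d=2$, $\tD$ & $0.54$ & $0.88$ & $0.39$ & $0.04$
\end{tabular}
\end{center}
By Lemma \ref{l-tp}, $\cG f>0$. Thus \eqref{box} is preserved, and $D>0$, $\tD>0$ at the fixed point. By \eqref{slope}, $D'(0)<0<\tD'(0)$.

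\medskip\noindent Step 4. Bounds for $\Sigma$.
We have $0\le\mathcal{B}M\le\frac2{\pi^2}|a|b<0.1$ and $0\le D(a)+\tD(b)\le\frac12$. So $\Sigma\le w_3\le1$, and $\Sigma>0$ wherever $w_3\ge0.6$.

Where $w_3<0.6$, the bound $x^{1/4}\le w_3$ gives $x<0.13$. Then $D(a)\le0.71\,w_3$ by \eqref{Gw}, and $\tD(b)\le x/2\le0.11\,w_3$. Since $b\le x/(1-x)$ and $|a|x^{3/4}\le\frac4{3e}$, also $\mathcal{B}M\le0.12\,w_3$. Hence $\Sigma\ge0.06\,w_3>0$.
\end{proof}

\end{document}
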